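\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rmk}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\veps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vs}{\varsigma}
\newcommand{\ee}{\mathfrak e}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\id}{{\rm id}}
\renewcommand{\div}{{\rm div}\,}
\def\d{\partial}

\title{\textsc{\Large Loss of uniqueness from smooth data for\\ density-dependent incompressible fluids in two dimensions}}
\author{Claude}
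\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
{\footnotesize
We prove that smooth initial data do not determine the motion of a two-dimensional ideal fluid with variable density. We construct a $C^\infty$ datum for the unforced density-dependent incompressible Euler equations on $\T^2$, with density uniformly as close to $1$ as we wish, and a time $T_*>0$ with the following properties:
\begin{enumerate}[(i)]
\item \emph{blow-up}: the solution is smooth before $T_*$ and becomes singular at $T_*$, although its vorticity and density gradient stay bounded in every $L^p$, $p<+\infty$;
\item \emph{non-uniqueness}: at $T_*$ it branches into infinitely many continuous weak solutions which conserve the kinetic energy and the distribution of the density, and into infinitely many others which dissipate energy.
\end{enumerate}
For constant density, a smooth datum has exactly one admissible solution for all times.
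}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q31 (primary); 35A02, 35B44, 76B03 (secondary).}
\paragraph*{\small Keywords:}{\footnotesize incompressible Euler equations; variable density; smooth data; blow-up; non-uniqueness; convex integration.}

\section{Introduction}

An incompressible inviscid fluid with density $\rho>0$, velocity $u$ and pressure $\Pi$ obeys the system
\begin{equation}\label{eq:E}
\left\{\begin{array}{l}
\d_t\rho+u\cdot\nabla\rho=0\\[.5ex]
\rho\,\d_tu+\rho\,(u\cdot\nabla)u+\nabla\Pi=0\\[.5ex]
\div u=0\,.
\end{array}\right.
\end{equation}
We consider it on $\T^2=(\R/2\pi\mathbb Z)^2$, without vacuum and without external forces. We ask whether a smooth initial state determines the motion for all times, as it does when $\rho$ is constant. The answer is negative.

\subsection{The homogeneous Euler equations}

When $\rho\equiv1$, the vorticity is transported by the flow. Smooth solutions are therefore global, and Yudovich \cite{Yud} proved existence and uniqueness for bounded vorticities. By weak-strong uniqueness (see \cite{DLS1}), a smooth solution is also the only weak solution with its datum whose energy does not exceed the initial one.

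Counterexamples to uniqueness under this energy condition must thus involve rough data. This is the case for the solutions of De Lellis and Sz\'ekelyhidi \cite{DLS1}, and for the solutions with unbounded vorticity of Vishik \cite{Vish} (with a force) and Coiculescu \cite{Coi} (without).

\subsection{The non-homogeneous case}

Density variations create vorticity, and the well-posedness theory for \eqref{eq:E} is local in time \cite{Dan,DF}. Fanelli singled out the derivative $\d_Xu$ of the velocity along $X=\nabla^\perp\rho$. A bound for it in $L^1_T(L^\infty)$ allows one to continue smooth solutions \cite{F1}, and gives a conditional version of Yudovich's existence and uniqueness theorem \cite{F2}.

Such a bound cannot be expected for all times. Following the layer cascades of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}, singularities were constructed for \eqref{eq:E} with a force in \cite{CLM}, and for the unforced three-dimensional Euler equations in \cite{OAI,ABC}. Blow-up of smooth solutions of \eqref{eq:E} on $\R^2$ is the subject of the recent preprint \cite{Blow}.

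Blow-up leaves open the question of uniqueness. A mild singularity might well have a single continuation compatible with the energy balance, and the purpose of a theory of weak solutions would be to find it. The known counterexamples for \eqref{eq:E} do not decide this. They concern discontinuous densities \cite{GKS}, or solutions which are only H\"older continuous from the start \cite{GK}.

\subsection{Overview of the main result}

We show that uniqueness can be lost at the first singular time, even among continuous solutions which conserve the energy. To our knowledge, this is the first example of non-uniqueness of admissible solutions of \eqref{eq:E} from smooth data. The proof has three parts.

\paragraph*{From large to small scales.}
We first build a blow-up out of thinner and thinner layers. Blow-up itself is not our point, but we need information beyond the singular time $T_*$, so we give a complete construction. The way of adding one layer comes from the three-dimensional constructions \cite{OAI,ABC}; see also the exposition \cite{Zheng}. From them we take the high-order expansion, the skew profile which preserves an upper bound on the pressure Hessian, the two-point problem for the corrections, and the slowly increasing orders of \cite{ABC}. In two dimensions, the vorticity of a layer must return to zero before that layer can amplify the next one. In \cite{CLM,AB} the layers are steered in the presence of a force. Here the steering is done by an auxiliary layer.

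\paragraph*{From small to large scales.}
This is the main step. We arrange that each layer, away from the point where its successor is placed, carries a very strong shear $\Sigma_j$ just after $T_*$. An amount $\ee$ of unresolved kinetic energy allows for a Reynolds stress, which extracts energy from this shear at a rate up to $|\Sigma_j|\,\ee$. The disturbances left behind by the finer layers grow at only half that exponential rate. Hence $\ee$ outgrows them, they can be erased, and the process moves on to the next coarser layer. The times needed are summable, so $\ee$ can start from zero at $T_*$. The idea that uncertainty may climb through infinitely many scales in finite time goes back to Lorenz \cite{Lor}; it is realised for rough data, by a different mechanism, in \cite{Coi}.

\paragraph*{Convex integration.}
The previous step yields a subsolution in the spirit of \cite{DLS1}. We remove its stress by Nash's iteration \cite{Nash}, with phases adapted from \cite{DLS2}. We perturb the flow map, so that the density is exactly transported at each step.

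\subsection*{Organisation of the paper}
Section \ref{s:res} contains the statement. Section \ref{s:layer} explains how to add one layer, and Section \ref{s:casc} constructs the blow-up. The subsolution is built in Section \ref{s:sub}, and non-uniqueness is proved in Section \ref{s:nonu}.

\subsection*{Notation}
We set $a^\perp=(-a_2,a_1)$, $(\nabla a)_{ij}=\d_ja_i$ and $(a\otimes b)_{ij}=a_ib_j$. Matrices carry the operator norm, and inequalities between them refer to quadratic forms. The Leray projector $\PP$ preserves constant fields. A dot denotes $\d_t$. The letter $C$ denotes constants, factors as well as exponents, which depend only on the objects fixed at the beginning of Subsection \ref{ss:lag}.

\section{Admissible solutions and main result}\label{s:res}

\begin{defin}
An \emph{admissible solution} of \eqref{eq:E} on $[0,T]$ is a pair $(\rho,u)$, continuous on $[0,T]\times\T^2$, with $\rho>0$, such that:
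\begin{enumerate}[(a)]
\item $\d_t(\rho u)+\div(\rho u\otimes u)$ is a gradient, in the sense of distributions;
\item $\d_t\beta(\rho)+\div(\beta(\rho)u)=0$ for every continuous function $\beta$, so in particular $\div u=0$;
\item the energy $\frac12\int\rho|u|^2\,{\rm d}x$ never exceeds its initial value $E_0$.
\end{enumerate}
\end{defin}

\begin{thm}\label{th:main}
For every $\delta\in\,]0,1/2]$ there are a datum $(\rho_0,u_0)\in C^\infty(\T^2)$, with $|\rho_0-1|\le\delta$ and $\div u_0=0$, and times $0<T_*<T$ such that the following holds.
\begin{enumerate}[\rm(i)]
\item System \eqref{eq:E} has a smooth solution with this datum on $[0,T_*[\,$. It extends continuously to $[0,T_*]\times\T^2$, and $\nabla\rho,\nabla u\in L^\infty([0,T_*];L^p)$ for all $p<+\infty$. However, $\nabla\rho$ is unbounded, and $\int_0^{T_*}\|\d_Xu\|_{L^\infty}\,{\rm d}t=+\infty$ for $X=\nabla^\perp\rho$.
\item There is a continuous non-decreasing function $\ee$ on $[0,T]$, vanishing exactly on $[0,T_*]$, with the following property. For every continuous function $E$ with $E_0-\ee/10\le E\le E_0$, there are infinitely many admissible solutions on $[0,T]$ whose energy equals $E(t)$ for every $t$. They all agree with the solution of {\rm(i)} on $[0,T_*]$, and any two of them differ at every time in $]T_*,T]$.
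\end{enumerate}
\end{thm}

\begin{rmk}
One may take $E\equiv E_0$, or a non-increasing $E$ which is smaller than $E_0$ after $T_*$. Branching cannot occur before $T_*$. Indeed, if $(\bar\rho,\bar u)$ is smooth and $(\rho,u)$ is admissible, the usual relative energy argument gives a linear Gr\"onwall inequality for $\int\rho|u-\bar u|^2+|\rho-\bar\rho|^2$.
\end{rmk}

\begin{rmk}
After $T_*$ we claim neither integrability of the vorticity nor the local energy inequality. Whether one of these further conditions restores uniqueness is not decided here.
\end{rmk}

\section{Adding a thin layer to a smooth flow}\label{s:layer}

\subsection{The Lagrangian setting}\label{ss:lag}

Fix an even cut-off $0\le\kappa\le1$ of Gevrey class $2$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $y_c=(0,1)$. Fix a Gevrey-$2$ function $\vr$ on $\T^2$, radial about $y_c$ and equal to $1$ for $|y-y_c|\ge3$, with $|\vr-1|\le\delta$ and $\nabla\vr(0)\ne0$. Put $m=\nabla\log\vr$. Let $\Phi_0(t,\cdot)$ rotate each $y$ about $y_c$ by the angle $\omega_0t\,\kappa(2|y-y_c|/3)$, where $\omega_0>0$ is small and fixed. This is the flow of a stationary solution with density $\vr$.

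In this section and the next, time ranges over $[0,T]$ with $1/2\le T\le1$. We consider maps $\Phi(t,y)$ such that $\Phi-y$ is periodic and $\det\nabla\Phi\ge1/2$, and we write
\begin{equation}\label{eq:H}
F=\nabla\Phi,\qquad g=\ddot\Phi,\qquad H=-(\ddot F+g\otimes m)F^{-1}.
\end{equation}
We call $\Phi$ a \emph{path} if $\det F=1$. It then consists of diffeomorphisms, and has density $\rho=\vr\circ\Phi^{-1}$ and velocity $u=\dot\Phi\circ\Phi^{-1}$. A path is a \emph{flow} if $\PP(\vr F^Tg)=0$. This means that $(\rho,u)$ solves \eqref{eq:E}, and then $H=\vr^{-1}\nabla^2\Pi\circ\Phi$ is symmetric. Flows which are smooth in space are also smooth in time.

A function has \emph{size} $K$ if $|\d^\alpha a|\le K^{|\alpha|+1}\alpha!^2$ for all multi-indices $\alpha$ in the variables other than $t$. A map has size $K$ if $\d_t^i(\Phi-y)$ has size $K$ for $i\le3$. We always take $K$ larger than a suitable constant. Sums, products and first derivatives of functions of size $K$ have size $K^C$, and so does $1/a$ if moreover $|a|\ge1/K$. We also use the norms
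\[
\|a\|_{i,L}=\sum_\alpha L^{-|\alpha|}\alpha!^{-2}\,\|\d^\alpha a\|_{C^i([0,T];H^3)}.
\]
If $a,\dots,\d_t^ia$ have size $K$, then $\|a\|_{i,L}\le K^C$ for $L\ge K^C$. Conversely, $\|a\|_{i,L}\le L$ implies that they have size $L^C$. By the Leibniz rule, bounded translation-invariant bilinear maps on $H^3$ are bounded for these norms, uniformly in $L$.

\begin{lemma}\label{l:der}
Let $\mc T$ be a linear operator and $\|\cdot\|$, $\|\cdot\|'$ two norms with $\|a\|\le K\|\mc Ta\|'$. Suppose that $\d^\alpha\mc Ta=\sum_{\beta\le\alpha}\binom\alpha\beta\mc T^{(\beta)}\d^{\alpha-\beta}a$, where $\mc T^{(0)}=\mc T$ and $\|\mc T^{(\beta)}a\|'\le K^{|\beta|+1}\beta!^2\|a\|$. Then, for $L\ge K^C$ and all $n$,
\[
\sum_{|\alpha|\le n}\frac{\|\d^\alpha a\|}{L^{|\alpha|}\alpha!^2}\le2K\sum_{|\alpha|\le n}\frac{\|\d^\alpha\mc Ta\|'}{L^{|\alpha|}\alpha!^2}.
\]
\end{lemma}

\begin{proof}
Apply the first hypothesis to $\d^\alpha a$ and sum. The terms with $\beta\ne0$ contribute at most $K^2\sum_{\beta\ne0}(K/L)^{|\beta|}\le1/2$ times the left-hand side.
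\end{proof}

Below, $\mc T$ is always invertible and $\mc T^{(\beta)}$ is obtained by differentiating its coefficients. Smoothness of the solutions follows by difference quotients.

\subsection{Correction of approximate flows}

For a displacement $\eta=F\zeta$, definition \eqref{eq:H} and the Piola identity give
\begin{align}
\vr(F+\nabla\eta)^T(g+\ddot\eta)&=\vr F^Tg+\nabla(\vr\,g\cdot\eta)+\vr F^T(\ddot\eta+H^T\eta)+\vr(\nabla\eta)^T\ddot\eta,\label{eq:exp1}\\
\det(F+\nabla\eta)&=\det F+\div(\zeta\det F)+\det\nabla\eta.\label{eq:exp2}
\end{align}
Accordingly, we define $\mc J\zeta=\PP\big[\vr F^T(\d_t^2+H^T)(F\zeta)\big]$.

\begin{lemma}\label{l:bvp}
Let $\Phi$ be a map of size $K$ with $H\le2$. Given $a$, and $b$ with zero mean, the problem $\mc J\zeta=\PP a$, $\div\zeta=b$, $\PP\zeta(0)=\PP\zeta(T)=0$ has a unique solution. For $L\ge K^C$ it satisfies
\[
\|\zeta\|_{3,L}\le K^C\big(\|\PP a\|_{1,L}+\|\nabla\Delta^{-1}b\|_{3,L}\big).
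\]
\end{lemma}

\begin{proof}
Subtracting $\nabla\Delta^{-1}b$, we may assume $b=0$. On divergence-free fields in $H^1_0(0,T;L^2)$, the quadratic form of $-\mc J$ is
\[
\iint\vr\,(|\dot\eta|^2-\eta\cdot H\eta)\ \ge\ (1-2/\pi^2)\iint\vr\,|\dot\eta|^2,\qquad\eta=F\zeta,
\]
by the Poincar\'e inequality in time. The Lax--Milgram theorem gives a unique solution, with norm at most $K^C\|\PP a\|_{L^2_tL^2}$. The coefficient $\PP\vr F^TF$ of $\ddot\zeta$ is invertible on divergence-free fields, with inverse bounded by $K^C$. Hence $\|\zeta\|_{C^3_tL^2}\le K^C\|\PP a\|_{C^1_tL^2}$. Lemma \ref{l:der} with $n=3$ replaces $L^2$ by $H^3$, and a second application concludes.
\end{proof}

\begin{lemma}\label{l:corr}
There is a constant $C_0$ with the following property. Let $\Phi$ be a map of size $K$ with $H\le2$, and let $\iota\le K^{-C_0}$. Assume that $\iota^{-1}\d_t^i(\det F-1)$, $i\le3$, and $\iota^{-1}\d_t^i(\vr F^Tg+\nabla Q)$, $i\le1$, have size $K$ for some $Q$. Then there is a flow $\Phi+\eta$ such that $\iota^{-1}\d_t^i\eta$ has size $K^{C_0}$ for $i\le3$. If $\det F(0)=1$, then $\eta(0)=0$.
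\end{lemma}

\begin{proof}
With $J=\det F$ and $\eta=F\zeta$, we must solve
\[
\mc J\zeta=-\PP(\vr F^Tg)-\PP\big(\vr(\nabla\eta)^T\ddot\eta\big),\qquad
\div\zeta=1-J+\div\big((1-J)\zeta\big)-\det\nabla\eta .
\]
The last right-hand side has zero mean. The map $(a,b)\mapsto\PP((\nabla a)^Tb)$ is bounded on $H^3$, since the curl of $(\nabla a)^Tb$ contains only first derivatives. The quadratic map $\nabla\Delta^{-1}\det\nabla\eta$ is also bounded on $H^3$. By Lemma \ref{l:bvp}, with $L=K^C$, the system is a fixed point problem for the norm $\|\cdot\|_{3,L}$. Its constant, linear and quadratic parts have norms at most $K^C\iota$, $K^C\iota$ and $K^C$. It is therefore a contraction on a ball of radius $2K^C\iota$. If $J(0)=1$, it preserves the condition $\zeta(0)=0$.
\end{proof}

\subsection{Waves}

Let $\Phi$ be a flow. A \emph{direction} is a constant vector $e$ with $m(0)\cdot e=1$. We put
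\[
v=Fe,\qquad\xi_0=-e^\perp,\qquad\xi=F^{-T}\xi_0=-v^\perp .
\]
For a scalar $c$, \eqref{eq:H} gives $(\d_t^2+H)(cv)=\ddot cv+2\dot c\dot v-(m\cdot e)cg$. The scalar products of this vector with $v$ and with $\xi$ are
\begin{equation}\label{eq:A}
\mc Ac=\d_t(|v|^2\dot c)-(m\cdot e)(g\cdot v)\,c,\qquad
\varpi[c]=2\dot c\det(\dot v,v)+(m\cdot e)\,c\det(v,g).
\end{equation}
A \emph{wave} $(e,c)$ is a non-zero solution $c(t)$ of $\mc Ac=0$ at $y=0$. Its \emph{weight} is $w=(c^2+\dot c^2)^{1/2}$. We write $c^\circ(t,y)$ for the solution of $\mc Ac^\circ=0$ which has the Cauchy data of $c$ at $t=0$.

\begin{lemma}\label{l:wave}
Let $\Phi$ be a flow of size $K$ with $H\le1$, and let $(e,c)$ be a wave with $|e|\le K$.
\begin{enumerate}[\rm(a)]
\item If $c(0)=0$, then $|c|\,|v(t,0)|$ is increasing, and $w(s)\le K^Cw(t)$ for $s\le t$.
\item Assume that $w(s)\le Kw(t)$ for $s\le t$, and restrict $y$ to a ball $|y|\le K^{-C}$. Let $\mc A\beta=a$, with zero Cauchy data at $t=0$. If $a/w$ has size $L\ge K$ on an interval $[0,t]$, then $\d_t^i\beta/w$ has size $L^C$ there for $i\le2$. The same holds for $i=3$ if $\dot a/w$ also has size $L$. Moreover, $\d_t^ic^\circ/w$ has size $K^C$ for $i\le3$.
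\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\dot c(0)>0$, $p=v/|v|$ and $x=c|v|$. The equation $p\cdot(\d_t^2+H)(xp)=0$ reads $\ddot x=(|\dot p|^2-p\cdot Hp)x$, and the coefficient is at least $-1$. Sturm comparison gives $x>0$ and $\dot x/x\ge\cot t\ge1/2$ for $t>0$. Hence $\ddot x\ge-2\dot x$, so $x$ and $\exp(2t)\dot x$ are non-decreasing. Finally, $w$ and $x+\dot x$ are comparable up to a factor $K^C$.

(b) At $y=0$, write the first-order system for $(\beta,\dot\beta)$ in the orthonormal frame whose first vector is $(c,\dot c)/w$. It is triangular, with coefficients bounded by $K^C$. The propagator from $s$ to $t\ge s$ has determinant $|v(s)|^2/|v(t)|^2$. Its diagonal entries are thus $w(t)/w(s)$ and $O(K^Cw(s)/w(t))$, and the remaining entry is at most $K^C\int_s^tw(t)w(s)w(\tau)^{-2}\,{\rm d}\tau$. All of them are at most $K^Cw(t)/w(s)$. Duhamel's formula and Gr\"onwall's lemma extend this bound to $|y|\le K^{-C}$. Therefore $\sup(|\beta|+|\dot\beta|+|\ddot\beta|)/w\le K^C\sup|a|/w$, and Lemma \ref{l:der} applies. For $i=3$ we differentiate the equation. For $c^\circ$ we take $\beta=c^\circ-c$.
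\end{proof}

\subsection{The new flow}

Given a large $S$ and an integer $k\ge2$, let $\chi(y)=\kappa(S^{2k}|y|)$. Let $f$ be the odd $2\pi$-periodic function with $f'(\theta)=(\kappa(S^2\theta)-\bar\kappa)/(1-\bar\kappa)$ on $[-\pi,\pi]$, where $\bar\kappa$ is the mean of $\kappa(S^2\theta)$. Then
\begin{equation}\label{eq:f}
-S^{-2}\le f'\le1,\qquad f'=1\ \text{ on }[-S^{-2},S^{-2}].
\end{equation}

\begin{prop}\label{p:layer}
There is an increasing sequence $A_k\ge3$ with the following property. Let $\Phi$ be a flow of size $K$ with $H\le1$, let $S\ge K^C$ and $|\theta_*|\le\pi$. Let $(e,c)$ be a wave such that
\[
|e|\le K,\qquad w(s)\le Kw(t)\ \text{ for }s\le t,\qquad w\le S,\qquad\varpi[c](t,0)\ge-1/S .
\]
Then there are $h\in[S^{-A_k},S^{-k^2}]$ and a flow $\Phi'$ on $[0,T]$, of size $S^{A_k}$, such that, for $i\le3$ and $\theta=\theta_*+\xi_0\cdot y/h$:
\begin{enumerate}[\rm(i)]
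\item $|\d_t^i(\Phi'-\Phi)|+\big|\d_t^i\big(F'-F-f'(\theta)\chi c^\circ\,v\otimes\xi_0\big)\big|\le h^{1-1/k}$;
\item $H'\le H+S^{-1/2}$;
\item $\|\d_t^i(\Phi'-\Phi)(t)\|_{C^k}\le h$ whenever $w(t)\le S^{-A_k}$, and $\Phi'(0)=\Phi(0)$ if $c(0)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Profile equations.} We look for a displacement $hY(t,y,\theta)$ and an additional pressure $h^2Q(t,y,\theta)+h\bar Q(t,y)$, periodic in $\theta$. Write $DY=(\nabla_yY)F^{-1}$. By \eqref{eq:exp1} and \eqref{eq:exp2}, the equations are
\begin{gather}
\ddot Y+HY+\vr^{-1}\big(\xi\,\d_\theta Q+F^{-T}\nabla\bar Q\big)+(\d_\theta Y\cdot\ddot Y)\xi
+h\big((DY)^T\ddot Y+\vr^{-1}F^{-T}\nabla_yQ\big)=0,\label{eq:P1}\\
\xi\cdot\d_\theta Y+h\big({\rm tr}\,DY+\xi\cdot{\rm adj}(DY)\,\d_\theta Y\big)+h^2\det DY=0.\label{eq:P2}
\end{gather}
We solve them in powers of $h$, with $Y=\sum h^j(\bar Y_j+\tilde Y_j)$, $Q=\sum h^jQ_j$ and $\bar Q=\sum h^j\bar Q_j$. Here $\bar Y_j$ is independent of $\theta$, while $\tilde Y_j$ and $Q_j$ have zero $\theta$-mean.

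Call a function \emph{moderate} if it has size $S^{C(j,k)}$. Call it \emph{weighted} if it is supported in ${\rm supp}\,\chi$ and its quotient by $w$ is moderate. As $w\le S$, weighted functions form an ideal among moderate ones. We show by induction that $\d_t^i\bar Y_j$ is moderate and $\d_t^i\tilde Y_j$ is weighted for $i\le3$, and that $Q_j,\dot Q_j$ are weighted. Every oscillating source term contains an oscillating factor, so it is weighted. We start with $\tilde Y_0=\chi c^\circ f(\theta)v$, and proceed as follows.

For $j\ge1$ write $\tilde Y_j=\alpha\xi+\beta v$. The oscillating part of \eqref{eq:P2} at order $j$ determines $\alpha$ from the lower orders. The $v$-component of the oscillating part of \eqref{eq:P1} then prescribes $\mc A\beta$, and we use Lemma \ref{l:wave}(b).

Next, for $j\ge0$, write $\bar Y_j=F\zeta$. The mean of \eqref{eq:P1} at order $j$ prescribes $\mc J\zeta$. The mean of \eqref{eq:P2} at order $j+1$ prescribes ${\rm tr}\,D\bar Y_j=\div\zeta$. Neither source contains $\bar Y_j$, because $\d_\theta Y$ has zero mean. The prescribed divergence has zero integral: the left-hand side of \eqref{eq:P2} is a Jacobian determinant minus $1$, so, averaging over $\theta_*$, its integral in $(y,\theta)$ vanishes for all $Y$ and $h$. Lemma \ref{l:bvp} gives $\bar Y_j$, and hence $\bar Q_j$. Note that $\bar Y_0=0$, since $ff'$ has zero mean. Finally, the $\xi$-component of the oscillating part of \eqref{eq:P1} determines $Q_j$. If $c(0)=0$, then all $\tilde Y_j$ and $\bar Y_j$ vanish at $t=0$, by induction.

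\emph{The Hessian.} Truncate at order $n=2C_0(k+1)+4$. Take for $h\le S^{-k^2}$ a negative power of $S$, depending only on $k$, so small that the finitely many factors $S^{C(k)}$ below are much smaller than $h^{-1/k}$. The map $\Phi+hY$ is well defined on the torus, since the oscillating terms are supported near $0$. It satisfies (i), with error $hS^{C(k)}$. As $\xi\cdot v=0$, the inverse of $F+a\,v\otimes\xi_0$ is $F^{-1}(I-a\,v\otimes\xi)$. So the matrix \eqref{eq:H} of this map is
\[
H-f'(\theta)\,\chi\,\varpi[c^\circ]\,\frac{\xi\otimes\xi}{|\xi|^2}+O\big(hS^{C(k)}\big).
\]
By Lemma \ref{l:wave}(b), on ${\rm supp}\,\chi$ the functions $c^\circ$, $\dot c^\circ$ and $\varpi[c^\circ]$ differ from their values at $y=0$ by at most $1/S$. Thus $-2/S\le\varpi[c^\circ]\le K^CS$ there, and \eqref{eq:f} gives $-f'\chi\varpi[c^\circ]\le K^C/S$.

\emph{Correction.} The map $\Phi+hY$ meets the hypotheses of Lemma \ref{l:corr}, with $h^{-2}$ in place of $K$ and $\iota=h^n$. The correction is at most $h^3$ in $C^3_tC^k$. This gives a flow $\Phi'$ satisfying (i) and (ii). In (iii), the mean terms contribute $h^2S^{C(k)}$ and the oscillating ones $w(t)h^{1-k}S^{C(k)}$. It remains to take $A_k$ large.
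\end{proof}

\section{Proof of Theorem \ref{th:main}: blow-up}\label{s:casc}

\subsection{Two model equations}

Set $s_1=1/\sqrt2$. In this subsection, primes denote derivatives in $s$. A \emph{model} is a pair $N_0,W_0\in C^2([s_-,s_1])$ such that, for some $a>0$,
\[
N_0(s_-)=N_0'(s_-)=0,\qquad N_0\ge a(s-s_-)^2,\qquad W_0(s_-)\ge a,\qquad W_0+N_0N_0''\ge0 .
\]
A \emph{$d$-solution} is a function $r$ on $[s_-+d,s_1]$ such that, for some $N$ and $W$,
\begin{equation}\label{eq:ric}
r'=W-r^2/N^2,\qquad r\ge-NN',\qquad\|N-N_0\|_{C^1}+\|W-W_0\|_{C^0}\le d^4 .
\end{equation}

\begin{lemma}\label{l:ric}
There is a solution $r_0$ of $r_0'=W_0-r_0^2/N_0^2$ on $]s_-,s_1]$, tending to $0$ at $s_-$, such that for small $d$ every $d$-solution satisfies
\[
|r|\le CN\ \text{ and }\ |r-r_0|\le Cd^2\ \text{ on }[s_-+2d,s_1],\qquad r\ge N/C\ \text{ on }[s_-+2d,s_-+1/C].
\]
Here $C$ depends only on $a$ and on the $C^2$ norms of the model.
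\end{lemma}

\begin{proof}
The function $\mu=r/N$ satisfies $N\mu'=W-N'\mu-\mu^2$ and $\mu\ge-N'$. Near $s_-$ we have $W\ge a/2$ and $|N'|\le\sqrt a/4$, so $N\mu'\ge a/4$ whenever $\mu\le\sqrt a/4$. On the whole interval, $N\mu'\le-\mu^2/2$ whenever $\mu\ge C$. As $\int_{s_-+d}^{s_-+2d}N^{-1}\ge1/(Cd)$, the bounds on $r/N$ follow.

Hence $r(s_-+2d)=O(d^2)$, and $r'=W_0-r^2/N_0^2+O(d^2)$ from then on. Let $\tilde r$ be a $\tilde d$-solution with $\tilde d\le d$. The difference $r-\tilde r$ solves a linear equation with source $O(d^2)$ and coefficient $-(r+\tilde r)/N_0^2\le C$. So $|r-\tilde r|\le Cd^2$.

Finally, $d$-solutions exist for all $d$. Take $r=N_0(x-N_0')$, where $x$ solves $N_0x'=W_0+N_0N_0''+N_0'x-x^2$ with $x(s_-+d)=0$; this $x$ stays non-negative and bounded. We let $r_0$ be their limit as $d\to0$.
\end{proof}

The \emph{first model} is $N_0=s^2$, $W_0=1-2s^2$ on $[0,s_1]$. The function $s^2(1-s)$ is a $d$-solution for every $d$, so it equals $r_0$. Note that $r_0/N_0^2$ is the logarithmic derivative of $s^{-1}\exp(-1/s)$.

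The \emph{second model} depends on a parameter $s_-=s_0\in\,]0,1/2]$. Put
\begin{gather*}
\beta(s)=\frac{2s^2\exp(1/s)}{1+s},\qquad b(s)=\beta(s_0)\,\frac{\exp(-1/s)}s,\qquad\nu=s_0^2\,\frac{1-s_0}{1+s_0},\\
N_0=\nu-(1-b)s^2,\qquad W_0=2\nu+(1-b)(1-2s^2).
\end{gather*}
Direct computations give $N_0(s_0)=0$, $W_0(s_0)=(1-s_0)/(1+s_0)$ and
\[
N_0'=\big(\beta(s_0)-\beta(s)\big)(1+1/s)\exp(-1/s),\qquad W_0+N_0N_0''=(1-b)^2+\nu b/s^2 .
\]
Moreover, $\beta'$ has the sign of $s^2+s-1$, and $\beta(s_1)<2.42<\beta(1/2)$. Hence $N_0''(s_0)>0$ and $N_0'>0$ on $]s_0,s_1]$, so this is a model. The solution $r_0$ depends continuously on $s_0$, since for given $d$ it is a $d$-solution for all nearby parameters.

\begin{lemma}\label{l:shoot}
There is a sequence of parameters $s_0$, with points $s_2$, such that in the second model
\[
r_0(s_2)=0,\qquad q:=-\frac{W_0(s_2)}{2N_0(s_2)}>0,\qquad q\longrightarrow0,
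\]
while $s_0$, $s_2-s_0$ and $s_1-s_2$ stay bounded below by a positive constant.
\end{lemma}

\begin{proof}
Let $\mc O$ be the relatively open set of parameters for which $r_0$ takes a negative value. As $s_0\to0$ we have $\beta(s_0)\to+\infty$, so $r_0(s_1)\le\int_{s_0}^{s_1}W_0\to-\infty$. Thus $\mc O\ne\emptyset$. For $s_0=1/2$ we have $b\le b(s_1)<0.85$, so $W_0>0$ and $r_0\ge0$. Hence $s_0^*=\sup\mc O$ does not belong to $\mc O$.

The function $(b-1)(1-2s^2)$ is strictly log-concave where it is positive. So $\{W_0\le0\}$ is an interval, with $W_0<0$ in its interior. With $c=\exp\int r_0/N_0^2$ we have $(r_0c)'=W_0c$. Therefore, if $s_0\in\mc O$, then $r_0$ has a zero $s_2$ with $W_0(s_2)<0$.

Let $s_0\to s_0^*$ within $\mc O$, with $s_2\to s_2^*$. In the limit model $W_0(s_2^*)\le0$, so $s_2^*$ is an interior point. It is a zero of the non-negative function $r_0$, and thus $W_0(s_2^*)=r_0'(s_2^*)=0$.
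\end{proof}

\subsection{The standard position}

Until the end of Subsection \ref{ss:cycle}, fields are evaluated at $y=0$. Set $e_*=-m(0)^\perp$ and $X=Fe_*$. Up to a constant factor, $X$ is $\nabla^\perp\rho$ along the trajectory of $0$. We have $\det(X,v)=1$ for every direction $e$, and $e+ae_*$ is again a direction for all $a\in\R$.

To \emph{insert} a wave $(e,c)$ with $w\le K^C$ in a flow of size $K$ means to apply Proposition \ref{p:layer} to the much larger wave $\Lambda c$, with
\[
\Lambda=K^B,\qquad S=\Lambda^2,\qquad f'(\theta_*)=1/\Lambda .
\]
The constant $B$ is fixed large compared with the exponents $C$ of Sections \ref{s:layer} and \ref{s:casc}, none of which depends on it. In particular, $K$ may be replaced by $K^C$ in the hypotheses of the proposition. The new flow has size $K^{D_k}$, where $D_k=2BA_k$. The factor $\Lambda$ will matter in Section \ref{s:sub}, but it is invisible at $y=0$. There, up to errors $O(h^{1/3})$,
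\begin{equation}\label{eq:ins}
X'=X+cv\ \text{ and }\ F'e=v\ \text{ in }C^1_t,\qquad g'=g .
\end{equation}
If $\omega_0$ is small and the first value of $K$ is large, summing (i) and (ii) of Proposition \ref{p:layer} shows that all flows obtained from $\Phi_0$ by successive insertions satisfy
\begin{equation}\label{eq:stand}
H\le1\ \text{ and }\ |g|+|\dot g|\le1\ \text{ everywhere},\qquad|g(t,0)|\ge\omega_0^2/2 .
\end{equation}

The \emph{frame at time} $t_0$ is given by $\gamma=|g(t_0)|$, $\bn=g(t_0)/\gamma$ and $\bt=-\bn^\perp$. For a small $\veps\ne0$ and $G\ge|\veps|^{-10}$, we introduce rescaled variables by
\begin{equation}\label{eq:scal}
\begin{gathered}
t=t_0+\lambda s,\qquad\lambda=|\veps|^{-1}(\gamma G)^{-1/2},\\
X=G\,(\mathsf X_1\bt+\veps\mathsf X_2\bn),\qquad v=(G\veps)^{-1}(\mathsf v_1\bt+\veps\mathsf v_2\bn).
\end{gathered}
\end{equation}
The \emph{window} is the interval $0\le s\le s_1$.

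\begin{defin}
A flow is in \emph{standard position} $(t_0,G,\veps)$ if it is defined up to the end of the window and, for some direction $e$,
\[
\|\mathsf X-(1,-2)\|_{C^1([0,s_1])}+\|\mathsf v-(s^2,1-2s^2)\|_{C^1([0,s_1])}\le|\veps| .
\]
\end{defin}

Physically, this describes a strong Rayleigh--Taylor unstable stratification, tilted by an angle of about $2\veps$, with negligible shear at $t_0$.

\begin{lemma}\label{l:reset}
There is a constant $C_1$ with the following property. Insert a wave $(e,c)$ with $|e|\le K$ in a flow of size $K$. Suppose that $\dot c(t_0)=0$ for some $t_0\le T-1/K$, and that in the frame at $t_0$
\[
c(t_0)v(t_0)=G(\bt-2\veps\bn),\qquad G=K^{C_1},\qquad1/K\le|\veps|\le1/C .
\]
Then the new flow is in standard position $(t_0,G,\veps)$.
\end{lemma}

\begin{proof}
The errors in \eqref{eq:ins}, and the resulting change of frame, are $O(G^{-10})$; we omit them. Remainders are measured in $C^1$ with respect to $s$, and the exponents $C$ in this proof do not depend on $C_1$. We have $\lambda\le K^CG^{-1/2}$, so $X'=c(t_0)v(t_0)+O(K^CG^{1/2})$. This is the required estimate for $X'$.

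Let $c_0=c(t_0)$. The direction $e-ae_*$ gives
\[
v'=v-aX'=\big[(1-ac_0)v-aX\big]-a(c-c_0)v .
\]
Choose $a$ so that $v'(t_0)\cdot\bt=0$. Then $a$ and $1-ac_0$ are $O(K^C/G)$, so the bracket equals $v'(t_0)+O(K^CG^{-3/2})$. From $\det(X',v')=1$ we get $v'(t_0)=\bn/G+O(K^CG^{-2})$. Next, $\mc Ac=0$ gives $\ddot c=c\,g\cdot v/|v|^2$ at $t_0$. By Taylor's formula, up to $O(K^CG^{-3/2})$,
\[
-a(c-c_0)v=-\frac{\lambda^2s^2}2\Big(\frac{g\cdot v}{|v|^2}\,v\Big)(t_0)=\frac{s^2\,(\bt-2\veps\bn)}{G\veps\,(1+4\veps^2)} .
\]
So the rescaled $v'$ is $(s^2,1-2s^2)+O(\veps^2+K^CG^{-1/2})$. It suffices to take $C_1$ large.
\end{proof}

\subsection{One cycle}\label{ss:cycle}

\begin{prop}\label{p:cycle}
Let $k\ge2$, and let $(s_0,s_2,q)$ be given by Lemma \ref{l:shoot}, with $q\le1/4$. Let a flow of size $K$, obtained from $\Phi_0$ by insertions, be in standard position $(t_0,G,\veps)$. Assume that $|\veps|$ is below a threshold depending on $(s_0,s_2,q)$, and that
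\begin{equation}\label{eq:gain}
2D_k^2\log K\le|\veps|^{-1/12}.
\end{equation}
Then one can insert two successive waves, on the interval from $0$ to the end of the window, so that the resulting flow, of size $K^{D_k^2}$, is in standard position $(t_0',G',\veps')$. As $\veps\to0$,
\[
t_0'=t_0+\lambda(s_2+o(1)),\qquad\veps'=-q\veps\,(1+o(1)).
\]
Both waves satisfy $c(0)=0$, and $\Lambda w\le S^{-A_k}$ on $[0,t_0]$.
\end{prop}

\begin{proof}
We use the variables \eqref{eq:scal} for both waves, and take $c(0)=0$. Suppose that $\mathsf v$ is bounded in $C^1$. By \eqref{eq:stand}, the equation $\mc Ac=0$ becomes
\[
\d_s(N^2\d_sc)=Wc,\qquad N=(\mathsf v_1^2+\veps^2\mathsf v_2^2)^{1/2},\qquad W=\mathsf v_2+O(|\veps|^3).
\]
By Lemma \ref{l:wave}(a), $r=N^2\d_sc/c$ satisfies the first two conditions in \eqref{eq:ric}.

Suppose that $r$ is a $d$-solution of one of the two models, with $|\veps|^{1/5}\le d\le|\veps|^{1/11}$. By Lemma \ref{l:ric}, $|c|$ grows by a factor $\exp(1/(Cd))$ between $s_-+2d$ and $s_-+3d$, and afterwards loses at most a factor $C$. We will normalise $c$ so that $w\le K^C$. Then Lemma \ref{l:wave}(a) and \eqref{eq:gain} give
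\[
\Lambda w\le S\exp\big(-|\veps|^{-1/12}\big)\le S^{-A_k}\qquad\text{at all times up to }s=s_-+2d .
\]
At those times $|\varpi[\Lambda c]|\le1/S$. At later times, \eqref{eq:A} and $|r|\le CN$ give
\[
\varpi[c]=\frac{\gamma c}{G\veps}\big(\mathsf v_1+O(\veps^2/d^2)\big),\qquad|\mathsf v_1|\ge d^2/C .
\]
So the wave can be inserted, provided its sign is chosen so that $c\,\mathsf v_1/\veps>0$ for $s\ge s_-+2d$.

\emph{The auxiliary wave.} Use the direction $e$ of the standard position. Then $r$ is a $d$-solution of the first model, with $d=|\veps|^{1/5}$. We may thus normalise $c$ so that $c=G^2\veps\big(b/\nu+O(|\veps|^{2/5})\big)$ in $C^1([s_0,s_1])$. This has the right sign, and we insert it.

\emph{The main wave.} In the new flow, use the direction $e-\nu(G^2\veps)^{-1}e_*$. By \eqref{eq:ins}, its rescaled vector is
\[
(1-b)(s^2,1-2s^2)-\nu(1,-2)+O(|\veps|^{2/5})=(-N_0,W_0)+O(|\veps|^{2/5})
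\]
in $C^1([s_0,s_1])$, where $(N_0,W_0)$ is the second model. So $r$ is now a $d$-solution of that model, with $d=|\veps|^{1/11}$. As $s_2$ is a simple zero of $r_0$, the function $\dot c$ vanishes at a time $t_0'$ with $s=s_2+o(1)$. In the frame at $t_0'$, the vector $v$ is parallel to $\bt-2\veps'\bn$, where
\[
-2\veps'=\frac{g\cdot v}{\det(v,g)}=-\veps\,\frac{W_0(s_2)}{N_0(s_2)}\,(1+o(1)).
\]
The right sign of $c$ is the one for which $cv\cdot\bt>0$. We normalise $c$ as in Lemma \ref{l:reset}, applied with the size $K^{D_k}$, and insert it.
\end{proof}

\subsection{Iteration}

For each $k\ge2$, choose parameters in Lemma \ref{l:shoot} with $(2q_k)^{-1/12}\ge D_{k+1}^2$. Let $\veps_k^*$ be the corresponding threshold.

We start from $\Phi_0$ on $[0,1]$, with $k=2$, a small $\veps>0$ and $K_0=\veps^{-2}$. At $y=0$, the matrix $F$ is a rotation, $g=\omega_0^2F(0,1)$, and $m(0)$ is parallel to $(0,1)$. Take the direction parallel to $(1,-2\veps)$. Then $|v|$ is constant, of order $1/\veps$, and $\ddot c=O(\veps^2)c$. Let $\dot c(1/2)=0$, and normalise $c$ as in Lemma \ref{l:reset}. The weight is nearly constant. In $\varpi[c]$ the first term is $O(|c|)$ and the second is at least $|c|/(C\veps)$. So this wave can be inserted, and we get a flow $\Phi_1$ in standard position. Its size is a fixed power of $1/\veps$. For small $\veps$, both \eqref{eq:gain} and $\veps\le\veps_2^*$ hold.

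Now we repeat Proposition \ref{p:cycle}. A cycle multiplies $\log K$ by $D_k^2$, and $|\veps|^{-1/12}$ by at least $D_{k+1}^2$. After it, \eqref{eq:gain} holds for both $k$ and $k+1$. We pass to $k+1$ as soon as $|\veps|\le\veps_{k+1}^*$. Thus the process never stops, and $k\to+\infty$. The windows are nested, and shrink to a time $T_*$ which corresponds to $s=s_2+o(1)$ in each of them.

Number the insertions by $j\ge1$. The $j$-th one uses a wave $(e_j,c_j)$ and parameters $k_j$, $\Lambda_j=K_{j-1}^B$, $S_j$, $h_j$. It yields a flow $\Phi_j$ on $[0,T_j]$, of size $K_j\ge1/h_j$, with density $\rho_j$ and velocity $u_j$. We record that, for $j\ge2$,
\begin{equation}\label{eq:rec}
w_j\le K_{j-1}^C,\qquad|\dot c_j(T_*)|\ge K_{j-1}^{-C},\qquad T_{j+1}-T_*\ge K_{j-1}^{-C},\qquad\log K_{j+1}\le K_{j-1}^C .
\end{equation}
Indeed, if $\Phi_i$ is in standard position, then $G$, $1/|\veps|$ and $1/\lambda$ are at most $K_{i-1}^C$. Since $T_{i+1}=T_{i+2}$ is the end of its window, this and \eqref{eq:gain} give the last two bounds. For an auxiliary wave, the second bound follows from $r=s_2^2(1-s_2)+o(1)$ at $T_*$. For a main wave, it follows by integrating $\d_t(|v|^2\dot c)=(g\cdot v)c=-2\gamma\veps'G'(1+o(1))$ from $t_0'$ to $T_*$.

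\begin{proof}[Proof of Theorem \ref{th:main}(i)]
By Proposition \ref{p:layer}(iii), $\Phi_j$ converges in $C^3([0,t];C^k)$ for all $t<T_*$ and all $k$. The limit is a flow, and it defines the datum and the smooth solution $(\rho,u)$. The density is a rearrangement of $\vr$. By Proposition \ref{p:layer}(i), $(\rho_j,u_j)$ converges uniformly on $[0,T_*]\times\T^2$, and
\begin{equation}\label{eq:grad}
\nabla u_j\circ\Phi_j=\dot F_jF_j^{-1}=\nabla u_{j-1}\circ\Phi_{j-1}+\Lambda_jf'(\theta)\chi\,\dot c_j^\circ\,v\otimes\xi+O(h_j^{1/3})
\end{equation}
for large $j$. The support of $\chi$ has area $O(S_j^{-4k_j})$, so the increment is $O(1/S_j)$ in $L^{k_j}$. The same applies to $\nabla\rho_j\circ\Phi_j=F_j^{-T}\nabla\vr$. This gives the $L^p$ bounds.

At the beginning of each window the later layers are negligible, so $|X|\ge G/2$ there, and $G\to+\infty$. Hence $\nabla\rho$ is unbounded. The last claim follows from the equation $(\d_t+u\cdot\nabla)\nabla^\perp\rho=(\nabla^\perp\rho\cdot\nabla)u$.
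\end{proof}

\section{A subsolution issued from the singularity}\label{s:sub}

For a smooth path $\Psi$ with density $\rho$ and velocity $u$, set
\[
\mc F[\Psi]=(\vr\ddot\Psi)\circ\Psi^{-1}=\d_t(\rho u)+\div(\rho u\otimes u),\qquad\mc E[\Psi]=\frac12\int\rho|u|^2\,{\rm d}x .
\]
A \emph{subsolution} is a smooth path $\Psi$ together with a continuous, symmetric, positive definite matrix field $R$ such that $\mc F[\Psi]+\div R$ is a gradient. Its \emph{total energy} is $\mc E[\Psi]+\frac12\int{\rm tr}\,R$.

For a vector field $a$ with zero mean, we put $\mc Ra=\nabla b+(\nabla b)^T-(\div b)I$, where $\Delta b=a$. This matrix is symmetric and trace-free, and $\div\mc Ra=a$. The operator $\mc R$ is bounded from $H^{-1}$ to $L^2$, and compact from $L^4$ to $C^0$.

\begin{prop}\label{p:sub}
There are $T>T_*$ and a continuous non-decreasing function $\ee$, vanishing exactly on $[0,T_*]$, with the following property. For each continuous $E$ with $E_0-\ee/10\le E\le E_0$, there is a subsolution on $]T_*,T]$ with total energy $E$. As $t\downarrow T_*$, its density, velocity and stress converge uniformly to $\rho(T_*)$, $u(T_*)$ and $0$.
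\end{prop}

The rest of this section proves the proposition. Throughout it, $o(\cdot)$ refers to $j\to+\infty$, uniformly in time. Since $h_j\le S_j^{-k_j^2}$, fixed powers of $K_{j-1}$ and of $S_j^{k_j}$ are $h_j^{-o(1)}$.

\subsection{The energy deficit}

For the $j$-th layer, $v$, $\xi$ and $\mc A$ refer to $\Phi_{j-1}$ and $e_j$. Its maximal shear at time $T_*$ is
\[
\Sigma_j=\Lambda_j\,\dot c_j(T_*)\,|v(T_*,0)|^2,\qquad K_{j-1}^{B-C}\le|\Sigma_j|\le K_{j-1}^{B+C}.
\]
The interval $J_j=[T_*,T_*+\Lambda_j^{-1/2}]$ is contained in $[0,T_{j+1}]$. On it, \eqref{eq:rec} and \eqref{eq:grad} give
\begin{equation}\label{eq:shear}
\nabla u_j\circ\Phi_j=\Sigma_j\Big(f'(\theta)\chi\,\frac{v\otimes\xi}{|v|^2}+o(1)\Big),\qquad\|\nabla\rho_j\|_{L^\infty}\le K_{j-1}^{B+C}=o(\Sigma_j^2).
\end{equation}
In particular, the symmetric part of $\nabla u_j$ has norm at most $(1/2+o(1))|\Sigma_j|$. Let $a_j=g_j\circ\Phi_j^{-1}$. On $[0,T_j]$, Proposition \ref{p:layer}(i) gives
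\begin{equation}\label{eq:diff}
|\rho_j-\rho_{j-1}|+|u_j-u_{j-1}|+|a_j-a_{j-1}|\le h_j^{1-o(1)},\qquad|F_j|+|\nabla(\rho_j,u_j,a_j)|\le h_j^{-o(1)}.
\end{equation}

Let $\delta_j=K_j^{-B'}$, where the constant $B'$ is large compared with the exponents $C$ of this section. Let $\mu_j=0.8|\Sigma_j|$. Define times $\tau_j\downarrow T_*$ by requiring that $I_j=[\tau_{j+1},\tau_j]$ have length
\[
|I_j|=\mu_j^{-1}\big(1+\log(\delta_j/\delta_{j+1})\big)\le K_{j-1}^C/\Lambda_j .
\]
For large $j$ we have $[T_*,\tau_j]\subset J_j$, and $|\Sigma_{j-1}|\,|I_j|=o(1)$. Choose a smooth function $\ee$ for $t>T_*$, constant near each $\tau_j$, such that
\[
\ee(\tau_j)=\delta_j,\qquad0\le\dot\ee\le\mu_j\ee\ \text{ on }I_j ,
\]
and extend it by zero to $[0,T_*]$. The choice of $|I_j|$ forces $\ee(t)\ge\delta_{j+1}\exp(\mu_j(t-\tau_{j+1})-1)$ on $I_j$. On $I_j\cup I_{j-1}$, set
\[
\ee_j=\min\{\ee,\delta_j\}-\delta_{j+1},\qquad M_j(t)=\min\{\ee,\delta_j\}\,\exp\big(0.6|\Sigma_{j-1}|(t-\tau_{j+1})\big).
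\]
The function $\ee_j$ will be the energy taken from the $j$-th layer, and $M_j$ will bound the resulting disturbance. Since $0.6/0.8=3/4$, we have the key inequality
\begin{equation}\label{eq:race}
M_j\le C\min\big\{\ee,\ \delta_j^{1/4}\ee^{3/4}\big\}\qquad\text{on }I_j\cup I_{j-1}.
\end{equation}

\subsection{Extracting energy from one layer}

\begin{lemma}\label{l:block}
For large $j$ there are a smooth path $\Psi_j$ on $[0,\tau_{j-1}]$, equal to $\Phi_j$ until slightly after $\tau_{j+1}$, and a smooth symmetric trace-free field $Z_j$, such that on $I_j\cup I_{j-1}$:
\begin{enumerate}[\rm(a)]
\item $\|\d_t^i(\Psi_j-\Phi_j)\|_{C^2}\le K_j^CM_j$ for $i\le2$;
\item $\|\PP(\mc F[\Psi_j]+\dot\ee_j\div Z_j)\|_{H^{-1}}=o(\ee)$, with $\int|Z_j|=1/|\Sigma_j|$ and $\|Z_j\|_{C^1}\le K_j^C$;
\item $\mc E[\Psi_j]=\mc E[\Phi_j]-\ee_j+o(\ee)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h=h_j$ and $e=e_j$. All perturbations below vanish up to time $\tau_{j+1}$. The linearised momentum and mass equations at $(\rho_j,u_j)$ are given by
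\[
\mc L_j(z,\vs)=\rho_j(\d_tz+u_j\cdot\nabla z+z\cdot\nabla u_j)+\vs a_j,\qquad
\mc M_j(z,\vs)=\d_t\vs+u_j\cdot\nabla\vs+z\cdot\nabla\rho_j .
\]
A divergence-free field $\zeta(t,y)$ \emph{generates along} $\Phi_j$ the pair defined by $(z,\vs)\circ\Phi_j=(F_j\dot\zeta,-\zeta\cdot\nabla\vr)$. This pair satisfies $\div z=0$, $\mc M_j(z,\vs)=0$ and
\begin{equation}\label{eq:lin}
\mc L_j(z,\vs)\circ\Phi_j=\vr\big(F_j\ddot\zeta+2\dot F_j\dot\zeta-(m\cdot\zeta)g_j\big)=\vr\,(\d_t^2+H_j)(F_j\zeta).
\end{equation}

\emph{Step 1: slowing down a thin slab.} Let $\psi\ge0$ be the multiple of
\[
\kappa\big(2S_j^2(\theta_*+\xi_0\cdot y/h)\big)\,\kappa\big(2S_j^{2k_j}|y|\big)
\]
with integral $1$. On its support $f'(\theta)\chi=1$. This support has width $h^{1+o(1)}$ and length $h^{o(1)}$ along $e$. Hence
\[
\|\psi\|_{L^2}+\|e\cdot\nabla\psi\|_{L^2}+h\|\nabla\psi\|_{L^2}\le h^{-1/2-o(1)}.
\]
Define $Z_j$ and $\beta$ by
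\[
Z_j\circ\Phi_j=-\psi\,\frac{v\otimes\xi+\xi\otimes v}{\Sigma_j|v|^2},\qquad\mc A\beta=\frac{\dot\ee_j|v|^2}{\vr\,\Sigma_j}.
\]
The field $Z_j$ satisfies the bounds in (b), and \eqref{eq:shear} gives
\begin{equation}\label{eq:work}
\int\nabla u_j:Z_j\,{\rm d}x=-1+o(1)\qquad\text{on }I_j .
\end{equation}
After $T_*$, the weight $w_j$ lies between $K_{j-1}^{-C}$ and $K_{j-1}^C$. By Lemma \ref{l:wave}(b), the functions $\beta,\dot\beta,\ddot\beta$ and any fixed number of their $y$-derivatives are at most $h^{-o(1)}\min\{\ee,\delta_j\}$ on ${\rm supp}\,\psi$.

Let $(z^0,\vs^0)$ be generated along $\Phi_j$ by $\nabla^\perp(\beta\psi)$. Write $\simeq$ for equality up to $h^{-1/2-o(1)}\min\{\ee,\delta_j\}$ in $L^2$, and put $\psi'=\xi_0\cdot\nabla\psi/|\xi_0|^2$. We have $\nabla^\perp(\beta\psi)\simeq\beta\psi'e$. Up to $h^{1-o(1)}$, we also have $F_je=v$, $\dot F_je=\dot v$, $F_j^{-T}\xi_0=\xi$ and $g_j=g_{j-1}$. By \eqref{eq:lin} and \eqref{eq:A},
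\[
\mc L_j(z^0,\vs^0)\circ\Phi_j\simeq\vr\,\psi'\,\frac{(\mc A\beta)\,v+\varpi[\beta]\,\xi}{|v|^2}.
\]
The part along $v$ is $\dot\ee_j\psi'v/\Sigma_j\simeq-\dot\ee_j(\div Z_j)\circ\Phi_j$. The part along $\xi$ is $\simeq\nabla P\circ\Phi_j$, where $P\circ\Phi_j=\vr\psi\varpi[\beta]/|v|^2$. Thus
\begin{equation}\label{eq:slab}
\mc L_j(z^0,\vs^0)=-\dot\ee_j\div Z_j+\nabla P+\Gamma,\qquad\Gamma\simeq0 .
\end{equation}
Estimating each term crudely, we also get $\|\Gamma\|_{H^6}\le K_j^C\min\{\ee,\delta_j\}$.

\emph{Step 2: the response of the coarser flow.} We cancel $\Gamma$ by linearising at the previous flow. Let $(z^1,\vs^1)$ be generated along $\Phi_{j-1}$ by the solution $\zeta$ of
\[
\mc J_{j-1}\zeta=-\PP(F_{j-1}^T\,\Gamma\circ\Phi_{j-1})
\]
with zero Cauchy data at $\tau_{j+1}$. This is a linear ordinary differential equation for divergence-free $L^2$ fields. By \eqref{eq:lin}, $\mc L_{j-1}(z^1,\vs^1)+\Gamma$ is a gradient. Let $N=\sup_{J_{j-1}}\|\nabla\rho_{j-1}\|_{L^\infty}$ and $x=\|\sqrt{\rho_{j-1}}\,z^1\|_{L^2}+N^{-1/2}\|\vs^1\|_{L^2}$. The energy estimate, \eqref{eq:stand} and \eqref{eq:shear} give
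\[
\dot x\le\Big(\big(\tfrac12+o(1)\big)|\Sigma_{j-1}|+CN^{1/2}\Big)x+C\|\Gamma\|_{L^2}\le0.6|\Sigma_{j-1}|\,x+C\|\Gamma\|_{L^2}.
\]
This holds for any source. It controls $\dot\zeta$, then $\zeta$ by integration, and $\ddot\zeta$ by the equation. So the inverse of $\mc J_{j-1}$ has norm at most $K_{j-1}^C$ from $C^0_tL^2$ to $C^2_tL^2$, on any interval $[\tau_{j+1},t]$, when both spaces carry the exponential weight appearing in $M_j$. With Lemma \ref{l:der} we conclude that, for $i\le2$,
\begin{equation}\label{eq:zeta}
\|\d_t^i\zeta\|_{L^2}\le h^{-1/2-o(1)}M_j,\qquad\|\d_t^i\zeta\|_{H^6}\le K_j^CM_j .
\end{equation}

\emph{Step 3: the linear error.} Put $U=u_j-u_{j-1}$, and solve
\[
(\d_t+u_j\cdot\nabla)\vs^2=-\div\big(\vs^1U+(\rho_j-\rho_{j-1})z^1\big).
\]
Transport by $u_j$ increases $H^{-1}$ norms by at most a factor $C\sup|F_j|^2$. So \eqref{eq:diff} and \eqref{eq:zeta} give $\|\vs^2\|_{H^{-1}}\le h^{1/2-o(1)}M_j$. Let $z=z^0+z^1$ and $\vs=\vs^0+\vs^1+\vs^2$. Then $\mc M_j(z,\vs)=0$. Furthermore,
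\begin{align*}
\mc L_j(z^1,\vs^1+\vs^2)-\mc L_{j-1}(z^1,\vs^1)={}&(\rho_j-\rho_{j-1})(\d_tz^1+u_{j-1}\cdot\nabla z^1+z^1\cdot\nabla u_{j-1})\\
&+\rho_j\div(U\otimes z^1+z^1\otimes U)+\vs^1(a_j-a_{j-1})+\vs^2a_j .
\end{align*}
By the same estimates, each term is at most $h^{1/2-o(1)}M_j$ in $H^{-1}$. Together with \eqref{eq:slab}, this yields
\begin{equation}\label{eq:linerr}
\big\|\PP\big(\mc L_j(z,\vs)+\dot\ee_j\div Z_j\big)\big\|_{H^{-1}}\le h^{1/2-o(1)}M_j .
\end{equation}
The linearised energy $L=\int(\rho_ju_j\cdot z+\vs|u_j|^2/2)$ satisfies $\dot L=\int u_j\cdot\mc L_j(z,\vs)$, because $\mc M_j(z,\vs)=0$ and $\rho_ja_j$ is a gradient. From \eqref{eq:race}, \eqref{eq:work} and \eqref{eq:linerr} we get $L=-\ee_j+o(\ee)$.

\emph{Step 4: the path.} Let $\Psi_j$ continue $\Phi_j$ with the velocity $u_j+z$. Then $\Phi_j^{-1}\circ\Psi_j$ is the flow map of the field $F_j^{-1}\,z\circ\Phi_j$. This field has norm at most $K_j^CM_j\le1$ in $C^1_tC^3$, which gives (a). If $\tilde\rho$ is the density of $\Psi_j$, then
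\[
\big(\d_t+(u_j+z)\cdot\nabla\big)(\tilde\rho-\rho_j-\vs)=-z\cdot\nabla\vs ,
\]
so $\tilde\rho=\rho_j+\vs+O(K_j^CM_j^2)$. Consequently, $\mc F[\Psi_j]=\mc F[\Phi_j]+\mc L_j(z,\vs)$ and $\mc E[\Psi_j]=\mc E[\Phi_j]+L$, up to $O(K_j^CM_j^2)$. By \eqref{eq:race}, this error is $O(K_j^C\delta_j^{1/4}\ee)=o(\ee)$. Items (b) and (c) follow.
\end{proof}

\subsection{Erasing the finer layers}

\begin{proof}[Proof of Proposition \ref{p:sub}]
Fix a large $j$ and write $h=h_{j+1}$, so that $K_j=h^{-o(1)}$. Let $\Theta=\Phi_j^{-1}\circ\Psi_{j+1}$ on $[0,\tau_j]$. Then $\Theta(0)=\id$. By Proposition \ref{p:layer}(i), Lemma \ref{l:block}(a) and \eqref{eq:race}, we have $|\d_t^i(\Theta-\id)|\le h^{1/3}$ for $i\le2$.

Let $I_j'$ be the final part of $I_j$, of length $1/\mu_j$. On it $\ee\ge\delta_j/3$. Take a smooth $\vartheta:I_j\to[0,\tau_j]$, equal to $t$ outside $I_j'$ and to $0$ near $\tau_j$, with two derivatives bounded by $K_j^C$. Define
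\[
\tilde\Theta(t)=\Theta(\vartheta(t)),\qquad\Psi=\Psi_j\circ\tilde\Theta\quad\text{on }I_j .
\]
Then $\Psi=\Psi_{j+1}$ near $\tau_{j+1}$ and $\Psi=\Psi_j$ near $\tau_j$. So these pieces form a smooth path on $]T_*,T]$, where $T=\tau_{j_0}$ for a large $j_0$.

Put $\alpha_i=\d_t^i\tilde\Theta\circ\tilde\Theta^{-1}$. For any path $Y$, the chain rule gives $\mc F[Y\circ\tilde\Theta]=\mc F[Y]+\mc G_Y\circ Y^{-1}$, where
\[
\mc G_Y=(\vr\circ\tilde\Theta^{-1})\big(\ddot Y+2\nabla\dot Y\,\alpha_1+\nabla^2Y(\alpha_1,\alpha_1)+\nabla Y\,\alpha_2\big)-\vr\,\ddot Y .
\]
This is linear in $Y$, with coefficients $O(h^{1/4})$. Thus $\mc G_{\Psi_j}=O(K_j^Ch^{1/4})$ and $\mc G_{\Psi_j}-\mc G_{\Phi_j}=O(K_j^Ch^{1/4}\ee)$. The maps on the segment between $\Phi_j$ and $\Psi_j$ have Jacobian at least $1/2$, so $\|\varphi\circ\Psi_j-\varphi\circ\Phi_j\|_{L^1}\le K_j^C\ee\|\varphi\|_{H^1}$ for all $\varphi$. It follows that
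\[
\mc F[\Psi]-\mc F[\Psi_j]=\mc F[\Phi_j\circ\tilde\Theta]-\mc F[\Phi_j]+o(\ee)\qquad\text{in }H^{-1}.
\]
The same relation holds for $\mc E$, because
\[
\mc E[Y\circ\tilde\Theta]-\mc E[Y]=\frac12\int\Big((\vr\circ\tilde\Theta^{-1})\,|\dot Y+\nabla Y\,\alpha_1|^2-\vr\,|\dot Y|^2\Big)\,{\rm d}y .
\]
On $I_j'$, both sides of these two relations are $O(K_j^Ch^{1/4})+o(\ee)=o(\ee)$. On $I_j\setminus I_j'$ we have $\Phi_j\circ\tilde\Theta=\Psi_{j+1}$, and Lemma \ref{l:block} applies to both $j$ and $j+1$, with $\dot\ee_{j+1}=0$ and $\ee_j+\ee_{j+1}=\ee-\delta_{j+2}$. Moreover, $\mc E[\Phi_i]=E_0+O(h_{i+1})=E_0+o(\delta_i)$, by Proposition \ref{p:layer}(iii) at $t=0$. In both cases we obtain, on $I_j$,
\begin{equation}\label{eq:fin}
\mc E[\Psi]=E_0-\ee+o(\ee),\qquad\|\phi\|_{H^{-1}}=o(\ee),\qquad\text{where }\phi=\PP\big(\mc F[\Psi]+\dot\ee\,\div Z_j\big).
\end{equation}
In addition, $\dot\ee Z_j$, $\dot\ee\,\div Z_j$ and $\mc F[\Psi]-\mc F[\Phi_j]$ are uniformly $O(K_j^C\delta_j)=o(1)$. So are the differences between the densities and between the velocities of $\Psi$ and $\Phi_j$. In particular, $\|\phi\|_{L^4}=o(1)$.

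To remove the mean of $\phi$, replace $\Psi$ by $\Psi+b(t)$, where $\ddot b\int\vr=-\int\phi$ and $b(T_*)=\dot b(T_*)=0$. This translates all fields and adds $\rho\ddot b$ to $\mc F$. Since $\ee$ is non-decreasing, $b$, $\dot b$ and $\ddot b$ are $o(\ee)$. So \eqref{eq:fin} persists, with $Z_j$ translated.

Let $R_0=\dot\ee Z_j-\mc R\phi$ on $I_j$. This field is trace-free, it tends uniformly to $0$ as $t\downarrow T_*$, and $\mc F[\Psi]+\div R_0$ is a gradient. Moreover,
\[
\int|R_0|\le\dot\ee/|\Sigma_j|+o(\ee)\le(0.8+o(1))\,\ee .
\]
If $j_0$ is large, then $\mc E[\Psi]+\int|R_0|<E_0-\ee/10\le E$. We take $R=R_0+(|R_0|+r(t))I$, where $r(t)>0$ is chosen so that the total energy is $E$. Note that $r\le C\ee$.
\end{proof}

\section{Proof of Theorem \ref{th:main}: non-uniqueness}\label{s:nonu}

\begin{lemma}\label{l:step}
Let $(\Psi,R)$ be a subsolution on $]T_*,T]$, with density $\rho$ and velocity $u$. Let $p$ be a unit vector, and let $a(t,x)$ be smooth and supported in the product of a compact interval $I\subset\,]T_*,T]$ and a small disc. Assume that $R>a^2p\otimes p$. For every $\iota>0$ there is a subsolution $(\Psi',R')$, with the same total energy and unchanged for $t\notin I$, such that
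\[
|u'-u|\le C|a|+\iota,\qquad|\rho'-\rho|+\|u'-u\|_{H^{-1}}+|R'-R+a^2p\otimes p|\le\iota .
\]
\end{lemma}

\begin{proof}
Let $n=-p^\perp$ and $D_t=\d_t+u\cdot\nabla$. Take $\alpha\in C_c^\infty(]-1,1[)$ with $\sum_{l\in\mathbb Z}\alpha(\cdot-l)^2=1$. Let $\omega_l=1$ for even $l$ and $\omega_l=2$ for odd $l$. For a large $N$, set
\[
a_l=\sqrt{2/\rho}\;a\;\alpha(Nn\cdot u-l),\qquad\varphi_l=\omega_l\big(n\cdot x-(l+2)t/N\big).
\]
Only finitely many $a_l$ are non-zero, and only consecutive ones overlap. On the support of $a_l$ we have $1/N\le|D_t\varphi_l|\le6/N$. With $\theta_l=\lambda\varphi_l$ and $\lambda\to+\infty$, let $\Xi(t,\cdot)$ be the time-one map of the divergence-free field
\[
-\lambda^{-2}\,\nabla^\perp\sum_l\frac{a_l\cos\theta_l}{\omega_lD_t\varphi_l}=\lambda^{-1}Ap+\lambda^{-2}A_1,\qquad A=\sum_l\frac{a_l\sin\theta_l}{D_t\varphi_l}.
\]
Since $p\cdot\nabla\varphi_l=0$, this field lifts to a smooth field of size $O(1/\lambda)$ in the variables $(x,\theta)$. Its coefficients are trigonometric polynomials of degree one in $\theta$. Hence
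\[
\Xi=x+\lambda^{-1}Ap+\lambda^{-2}A_2+O(\lambda^{-3})
\]
as a smooth function of $(t,x,\theta)$, where $A_2$ has degree at most two. The inverse map shifts $x$ and $\theta$ by $\lambda^{-1}$ times polynomials of degree one, up to $O(\lambda^{-2})$.

For the path $\Xi\circ\Psi$, the density, velocity and force, composed with $\Xi$, are $\rho$, $D_t\Xi$ and $\rho D_t^2\Xi$. Therefore
\begin{gather*}
\rho'=\rho+O(1/\lambda),\qquad u'=u+p\sum_la_l\cos\theta_l+O(1/\lambda),\\
\mc F[\Xi\circ\Psi]=-\lambda\rho\,p\sum_la_lD_t\varphi_l\sin\theta_l+\mc F_0(t,x,\theta)+O(1/\lambda),
\end{gather*}
where $\mc F_0$ has degree at most two. These formulas hold with arbitrary constant shifts of the phases. Averaging $\d_t(\rho'u')+\div(\rho'u'\otimes u')$ over the shifts shows that the $\theta$-mean of $\mc F_0$ is $\mc F[\Psi]+\div(a^2p\otimes p)$. Up to terms of order $1$ and degree one, the term of order $\lambda$ is $\div R_1$, where
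\[
R_1=\rho\,(p\otimes n+n\otimes p)\sum_l\omega_l^{-1}a_lD_t\varphi_l\cos\theta_l=O(|a|/N).
\]
Because consecutive $\omega_l$ differ, each non-constant mode that occurs has spatial frequency at least $\lambda$. Thus
\[
\mc F[\Xi\circ\Psi]=\mc F[\Psi]+\div(a^2p\otimes p+R_1)+\phi ,
\]
where, for fixed $N$, the remainder $\phi$ is bounded and tends weakly to zero in $x$, uniformly in $t$.

Let $\Psi'=\Xi\circ\Psi+b$, with $b(t)\int\vr=-\int\rho\,(\Xi-x)\,{\rm d}x$. Then $b=0$ outside $I$, the force $\mc F[\Psi']$ has zero mean, and $b,\dot b,\ddot b\to0$. Define $R'$ as the translate by $b$ of
\[
R-a^2p\otimes p-R_1-\mc R(\phi+\rho'\ddot b).
\]
The last term tends to zero uniformly. Also $\mc E[\Psi']\to\mc E[\Psi]+\frac12\int a^2$, uniformly in $t$. So adding to $R'$ a small time-dependent multiple of the identity restores the total energy. It suffices to take $N$ large, and then $\lambda$ large.
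\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Let $(\Psi,R)$ be a subsolution. Take a fine, locally finite partition $\sum\chi_i^2=1$ of $]T_*,T]\times\T^2$ with bounded overlap. Diagonalising $R$ at one point of each support, we find smooth functions $a_i$ with bounded overlap and unit vectors $p_i$ such that
\[
R/3\le\sum_ia_i^2\,p_i\otimes p_i\le2R/3 .
\]
Apply Lemma \ref{l:step} to these terms one after another, with sufficiently small summable errors. Only finitely many steps affect a given compact time interval. We obtain a subsolution with the same total energy such that, for each $t$,
\[
0<R'\le\tfrac34R,\qquad\|(\rho',u')(t)-(\rho,u)(t)\|_{L^\infty}\le C\|R(t)\|_{L^\infty}^{1/2}.
\]

Iterate this, starting from the subsolution of Proposition \ref{p:sub}, whose fields we denote by $(\bar\rho,\bar u,\bar R)$. The stresses tend to zero, and the densities and velocities converge uniformly to a pair $(\rho,u)$ with
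\[
\|(\rho,u)(t)-(\bar\rho,\bar u)(t)\|_{L^\infty}\le C\|\bar R(t)\|_{L^\infty}^{1/2}.
\]
This pair solves the momentum equation, and its energy is $E(t)$ for every $t$. It satisfies the equation for every $\beta(\rho)$, because each approximation comes from a smooth path. As $\bar R(t)\to0$ for $t\downarrow T_*$, it joins continuously with the solution of part (i). Together they form an admissible solution on $[0,T]$.

Finally, consider the continuous function
\[
\sigma(t)=\|\rho(t)-\bar\rho(t)\|_{L^\infty}+\|u(t)-\bar u(t)\|_{H^{-1}} .
\]
It is positive on $]T_*,T]$, since $(\rho,u)$ has more energy than $(\bar\rho,\bar u)$. On the other hand, by reducing the errors $\iota$ we can make it smaller than any prescribed positive continuous function on $]T_*,T]$. We may thus construct solutions successively, with $\sigma_{n+1}\le\sigma_n/2$. Any two of them differ at every time in $]T_*,T]$. This proves Theorem \ref{th:main}.
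\end{proof}

\end{document}
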